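\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\hat h}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}

\begin{document}

\title{Integral multiples of points on elliptic curves with large $j$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E:y^2=x^3+Ax+B$ be an elliptic curve with integer coefficients and naive height $H$, and suppose that $|j(E)|\geq H^\delta$ for some $\delta>0$. We show that no multiple $[n]P$ of a non-torsion point $P\in E(\Q)$ is integral once $n$ exceeds a constant depending only on $\delta$. We also obtain a uniform primitive divisor theorem for these curves, and the Hall--Lang conjecture for their subgroups of bounded rank generated by points of height $O(\log H)$. The results are unconditional. They follow from a form of Siegel's theorem that is uniform in the curve.
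\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be the elliptic curve
\begin{equation}\label{eq:E}
y^2=x^3+Ax+B,\qquad A,B\in\Z,
\end{equation}
with invariant $j$ and naive height $H=\max(4|A|^3,27B^2)$. Let $P\in E(\Q)$ have infinite order. By Siegel's theorem, $[n]P$ is not integral for large $n$. For quasi-minimal equations one expects this to hold for all $n$ beyond an absolute constant. Such a bound would follow from two conjectures of Lang \cite{La78,La83}: the lower bound $\hh(P)\gg\log H$, and the Hall--Lang conjecture, which says that integral points satisfy $|x|\le H^{O(1)}$.

Much is known about the \emph{number} of integral multiples. Silverman \cite{Si87} bounded it for curves with integral $j$-invariant, and Hindry and Silverman \cite{HS} bounded it in terms of the Szpiro ratio. Amoyal \cite{Am} has recently bounded the number of integral points on Legendre curves in terms of the rank. Ingram \cite{In} showed that at most one $[n]P$ is integral beyond a threshold depending on the Tamagawa numbers, and Stange \cite{St} gave a threshold depending on the ratio of the heights of $E$ and $P$. Ghadermarzi \cite{Gh} proved that a point on a quasi-minimal Mordell curve has at most three integral multiples with $n>1$.

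These results do not give a uniform bound for the \emph{largest} integral multiple. As is pointed out in \cite[Section 6]{Gh}, a gap principle controls the second largest one, and the largest is left to linear forms in elliptic logarithms, whose bounds grow with the curve. The situation is the same for primitive divisors. Ingram and Silverman \cite{IS} bound the number of exceptional indices, while uniform bounds for the indices themselves, as in \cite{EMW}, rely on special properties of the point or of the index.

In this paper we bound the largest integral multiple, for all points at once, on the curves satisfying
\begin{equation}\label{eq:hyp}
|j|\geq H^{\delta},
\end{equation}
where $\delta>0$ is fixed but arbitrary. Up to constants, \eqref{eq:hyp} says that the discriminant is at most $H^{1-\delta}$ in absolute value. Nothing is assumed about the bad primes or the Szpiro ratio. For small $\delta$, the condition holds for $\gg X^{5/6-\delta}$ of the $\asymp X^{5/6}$ equations with $H\le X$.

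Throughout, $\Qb\subset\C$, and $h$ is the absolute logarithmic height. For an elliptic curve over $\Qb$ we write $\lambda$ for the N\'eron local height on its complex points, and we put
\[
\ell=\log\max(|j|,3).
\]
In Section \ref{sec3} we prove the following uniform version of Siegel's theorem.

\begin{theorem}\label{main1}
Let $r,d,\kappa\geq1$ and $\varepsilon>0$. There is a constant $C=C(r,d,\kappa,\varepsilon)$ with the following property. Let $E$ be an elliptic curve over a number field $K\subset\C$ of degree at most $d$, and let $P_1,\dots,P_r\in E(K)$. Suppose that
\[
h(j)\le\kappa\ell\qquad\text{and}\qquad \hh(P_i)\le\kappa\ell\quad(1\le i\le r).
\]
Then every non-zero point $Q$ of the group generated by the $P_i$ satisfies
\[
\lambda(Q)\le\varepsilon\,\hh(Q)+C\ell .
\]
\end{theorem}

The point is that the error term is linear in $\ell$. The bounds for linear forms in elliptic logarithms involve a product of heights, and so give a higher power of $\ell$.

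Write $D_n^2$, with $D_n>0$, for the denominator of $x([n]P)$. A primitive divisor of $D_n$ is a prime dividing $D_n$ and no earlier term. In Section \ref{sec4} we deduce our main result.

\begin{theorem}\label{main2}
For every $\delta>0$ there is a constant $N(\delta)$ with the following property. Let $E$ be a curve \eqref{eq:E} with $|j|\geq H^\delta$, and let $P\in E(\Q)$ be a non-torsion point.
\begin{itemize}
\item[(a)] The point $[n]P$ is not integral for any $n>N(\delta)$.
\item[(b)] If $D_1\le H^{1/\delta}$, then $D_n$ has a primitive divisor for every $n>N(\delta)$.
\end{itemize}
\end{theorem}

For example, one absolute constant bounds the integral multiples of all non-torsion rational points on all Legendre curves with integer parameter. In the last section we treat such families, and we prove the following case of the Hall--Lang conjecture.

\begin{theorem}\label{main3}
Let $E$ be a curve \eqref{eq:E} with $|j|\geq H^\delta$, and let $P_1,\dots,P_r\in E(\Q)$ satisfy $\hh(P_i)\le\delta^{-1}\log H$. If an integral point $Q$ has a positive multiple in the group generated by the $P_i$, then $|x(Q)|\le H^{C}$, where $C$ depends only on $r$ and $\delta$.
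\end{theorem}

We do not reach the conjectured bound for all curves. In particular, \eqref{eq:hyp} excludes the Mordell curves. We also do not compute our constants. A proof of Vojta's conjecture, which implies the two conjectures of Lang above, has been announced by Alp\"oge. According to \cite[\S1.4]{Tu}, the accompanying archive gives statements without proofs, and we make no use of it.

The proof of Theorem \ref{main1} starts, as Siegel's does, by writing $Q=[m]Q'-R$ with $R$ small. If $Q$ is close to the origin, then $Q'$ is close to one of the $m^2$ points $R/m$. Roth's theorem does not apply, since the field of definition of $R/m$ varies with the curve. However, after a translation by a point of order two, every generator lies very close to the node of a singular cubic. Near the node, Tate's uniformization splits the points $R/m$ into packets of at most $m$ conjugates. We turn this splitting into an irrationality exponent $O(m)$, in place of Liouville's $m^2$.

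Splitting at a degenerate fibre is the basis of Runge's method; see \cite{BP} for modular curves. Our auxiliary construction follows Thue. It borrows from Chudnovsky's graded Pad\'e approximations \cite{Ch}, which treat algebraic functions of one variable near a rational branch, and from the equivariant Thue--Siegel method of \cite{BPV}. A related use of Thue's method in pencils appears in \cite{AMZ}. The non-vanishing comes from Faltings' product theorem.

\section{Preliminaries}

We normalize $\hh$ as in \cite{AEC}, and local heights as in \cite[Chapter VI]{ATAEC}, so that they do not depend on the Weierstrass equation. Consider a Weierstrass equation whose coefficients have degree at most $d$ and height at most $h_0$, where $h_0\geq1$. For a complex point $Q$, let $\|Q\|$ be the least absolute value of an elliptic logarithm of $Q$. Every non-zero period has absolute value at least $e^{-O(h_0)}$, and for $Q\neq O$ we have
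\begin{equation}\label{eq:local}
\lambda(Q)=\tfrac12\log^+|x(Q)|+O(h_0)=\log^+\|Q\|^{-1}+O(h_0).
\end{equation}
If $Q$ is algebraic, then also
\begin{equation}\label{eq:global}
\hh(Q)=\tfrac12h(x(Q))+O(h_0).
\end{equation}
The constants depend only on $d$. For \eqref{eq:global} and the first part of \eqref{eq:local}, see \cite{Si90}. The other assertions follow from the Laurent expansion of $\wp$, after rescaling the equation so that its coefficients are bounded.

We need the following consequence of David's theorem \cite{Da}; see \cite[Lemma 6.1.1]{Ma}.

\begin{lemma}\label{david}
Let $P$ be a non-torsion rational point on a curve \eqref{eq:E}. For $n\geq1$ we have
$\lambda([n]P)\ll(\log n+\hh(P)+\log H)^6$, with an absolute implied constant.
\end{lemma}

In what follows $t=(t_1,\dots,t_g)$ is a tuple of variables. The next lemma is the case of one factor of Faltings' product theorem \cite{Fa}.

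\begin{lemma}\label{product}
Given $g\geq1$ and $\eta>0$, there is a non-zero $F_0\in\Q[t]$ with the following property. Let $W\geq1$ be an integer, and let $F\in\Z[t]$ be non-zero, of degree at most $W$, with coefficients at most $e^W$ in absolute value. Then $F_0$ vanishes at every point of $\Qb^g$ where $F$ has multiplicity at least $\eta W$.
\end{lemma}

\begin{proof}
Bounded $W$ gives finitely many $F$, so let $W$ be large. Homogenize $F$ and multiply it by a coordinate of $\mathbb P^1$, to get a form of bidegree $(W,1)$ on $\mathbb P^g\times\mathbb P^1$. If $a$ is a point as in the statement, this form has index at least $\eta$ along $\{a\}\times\mathbb P^1$. By the product theorem, in the form of the Corollary in \cite[Section 1]{Ev}, this line lies in a proper product subvariety $Z_1\times Z_2$. Moreover, the degree of $Z_1$, its height and the degree of its field of definition are bounded in terms of $g$ and $\eta$. Since $Z_2=\mathbb P^1$, the variety $Z_1$ is proper. By Northcott's theorem it belongs to a finite set.
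\end{proof}

We also use Eisenstein's theorem. If $f=\sum f_\gamma t^\gamma\in\Q[[t]]$ is algebraic over $\Q(t)$, then $f$ converges near the origin, and there is an integer $c\geq1$ with $c^{|\gamma|+1}f_\gamma\in\Z$ for all $\gamma$. To obtain the integrality in several variables, apply the one-variable theorem over the ring $\Z[t]$ to the series $f(Tt)$ in $T$, and then use Gauss's lemma.

\section{Proof of Theorem \ref{main1}}\label{sec3}

We argue with sequences and omit their index from the notation. A sequence of points $a\in\Qb^g$ is called \emph{generic} if each non-zero polynomial in $\Q[t]$ vanishes at only finitely many of its terms.

\subsection{Values of algebraic functions}

In the following proposition, the exponent depends on the local degree $s$ and not on the degree of $\Pi$.

\begin{proposition}\label{thue}
Let $g,d,\kappa,s$ be positive integers, and let $\Pi\in\Z[t,Y]$ be monic and squarefree in $Y$. Suppose that every monic irreducible factor $\Pi_1$ of $\Pi$ in $\Q[[t]][Y]$ with $\Pi_1(0,0)=0$ has degree at most $s$. Consider a sequence of real numbers $\ell\to\infty$, and sequences $a\in\Qb^g$ and $\theta,\xi\in\Qb$, such that
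\begin{itemize}
\item[(i)] the sequence $a$ is generic, $\sum_i h(a_i)\le\kappa\ell$, and $\max_i|a_i|\le e^{-\ell/\kappa}$;
\item[(ii)] $\Pi(a,\theta)=0$ and $\theta\to0$;
\item[(iii)] $[\Q(a,\xi):\Q]\le d$ and $h(\xi)/\ell\to\infty$.
\end{itemize}
Then all but finitely many terms satisfy
\[
\log|\xi-\theta|\geq-c\,s\,h(\xi),\qquad\text{where } c=12d\kappa(3d\kappa^2)^g .
\]
\end{proposition}

\begin{proof}
Implied constants may depend on $\Pi,g,d,\kappa,s$, but not on the term of the sequence. We discard finitely many terms whenever convenient.

The coefficients of the monic factors of $\Pi$ are algebraic power series, so they converge at $a$. By splitting the sequence into finitely many parts, we may assume that $\Pi_1(a,\theta)=0$ for a fixed monic irreducible factor $\Pi_1$. Then $\Pi_1(0,0)=0$, so $\deg\Pi_1\le s$. Write $\Pi=\Pi_1\Pi_2$, and put
\[
M=3d\kappa^2,\qquad D=4sM^g,\qquad W=\lceil Dh(\xi)/\ell\rceil .
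\]
Thus $M$ and $D$ are fixed, while $W\to\infty$. Note that $W+\ell=o(W\ell)$.

\medskip\noindent\emph{Step 1: the splitting field.}
Let $\mathcal F$ be the splitting field of $\Pi$ over $\Q(t)$, and let $f_1,\dots,f_n\in\mathcal F$ be the roots. Let $k$ be the algebraic closure of $\Q$ in $\mathcal F$, and fix an embedding $k\subset\Qb$. Choose $\phi$ integral over $\Z[t]$ with $\mathcal F=k(t,\phi)$. Let $\Xi\in\mathcal O_k[t,Y]$ be its minimal polynomial over $k(t)$, of degree $\mu$. Since $k$ is algebraically closed in $\mathcal F$, the polynomial $\Xi$ is irreducible over $\Qb(t)$.

Let $\Delta\in\Z[t]$ be the product of the discriminant of $\Pi$ and the norm of the discriminant of $\Xi$. Every element of $\mathcal F$ that is integral over $\Z[t]$ lies in $\Delta^{-1}\mathcal O_k[t,\phi]$.

The ring $\mathcal B=k[[t]][Y]/(\Xi)$ is free over $k[[t]]$ with basis $1,\phi,\dots,\phi^{\mu-1}$. Put
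\[
\Omega_i=\Delta^n\,\Pi_2(t,f_i)\in\mathcal B\qquad(1\le i\le n).
\]
Let $T_i$ be the matrix of multiplication by $\Omega_i$, and let $r_i$ be its rank. The entries of $T_i$ are $\mathcal O_k[t]$-linear combinations of the coefficients of $\Pi_2$. The algebra $\mathcal B\otimes\Frac k[[t]]$ is a product of fields, each containing $\mathcal F$. In each of these fields exactly $\deg\Pi_1$ of the $\Omega_i$ are non-zero. Hence
\begin{equation}\label{eq:rank}
r_1+\dots+r_n=\mu\deg\Pi_1\le\mu s .
\end{equation}

Select $r_i$ independent rows of $T_i$. By Cramer's rule there is a constant $c_0$ with the following property: if the selected entries of a vector $T_iw$, with $w\in k[[t]]^\mu$, vanish to order at least $MW$ at the origin, then all its entries vanish to order at least $MW-c_0$.

\medskip\noindent\emph{Step 2: the auxiliary polynomial.}
Let $V\subset\mathcal F$ be the $k$-vector space with basis
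\[
t^\alpha\phi^\nu\qquad(0\le\alpha_1,\dots,\alpha_g<W,\quad 0\le\nu<\mu).
\]
We look for a non-zero polynomial $\Phi(\Theta,X)$ in new variables $\Theta=(\Theta_1,\dots,\Theta_n)$ and $X$, of degree less than $D$ in each variable and with coefficients in $V$, such that
\begin{equation}\label{eq:cond}
\Omega_i\,\Phi(\Theta,\Theta_i)\in(t_1,\dots,t_g)^{MW-c_0}\,\mathcal B[\Theta]\qquad(1\le i\le n).
\end{equation}

There are $D^{n+1}\mu W^g$ unknowns in $k$. The polynomial $\Phi(\Theta,\Theta_i)$ has at most $2D^n$ coefficients, and we impose the vanishing only on the selected rows. By \eqref{eq:rank}, the number of linear equations is at most
\[
2D^n\mu s(MW)^g=\tfrac12D^{n+1}\mu W^g .
\]
By Eisenstein's theorem we may take the coefficients of these equations in $\mathcal O_k$, with all conjugates at most $e^{O(W)}$. Siegel's lemma over the fixed field $k$ gives a non-zero $\Phi$ whose coordinates lie in $\mathcal O_k$ and have all conjugates at most $e^{O(W)}$. This bound does not involve $\ell$, which will be essential in Step 4.

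\medskip\noindent\emph{Step 3: specialization.}
By genericity, $\Delta(a)\neq0$. Choose a root $b$ of $\Xi(a,Y)$ and put $L=k(a,b,\xi)$, a field of bounded degree. Identify $\phi$ with the root of $\Xi$ in $L[[t-a]]$ whose value at $a$ is $b$. Since $\Xi$ is irreducible over $L(t)$, this embeds $V\otimes_kL$ in $L[[t-a]]$. The values $\theta_i=f_i(a)\in L$ are the $n$ roots of $\Pi(a,Y)$. Both $b$ and the $\theta_i$ have height $O(\ell)$.

Choose a multi-index $\beta$, with $|\beta|$ minimal, such that
\[
\Phi^*(X)=(\partial_\Theta^\beta\Phi)(\theta_1,\dots,\theta_n,X)\in(V\otimes_kL)[X]
\]
is non-zero. Apply $\partial^\beta_\Theta$ to \eqref{eq:cond} and put $\Theta=(\theta_1,\dots,\theta_n)$. In the chain rule, all terms involving $\partial_X$ vanish by the minimality of $|\beta|$. Therefore
\begin{equation}\label{eq:small}
\Omega_i\,\Phi^*(\theta_i)=\sum_{\nu<\mu}S_{i\nu}(t)\phi^\nu,\qquad S_{i\nu}\in L[[t]],\quad \ord_0S_{i\nu}\geq MW-c_0 .
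\end{equation}
Here the vector $(S_{i\nu})_\nu$ is obtained by applying $T_i$ to a vector of polynomials. These polynomials have degree $O(W)$, and all conjugates of their coefficients are at most $e^{O(W+\ell)}$.

We have $\Phi^*(\xi)\neq0$. Otherwise $\xi$ would be a root of a non-zero coordinate of $\Phi^*(X)$, which has degree less than $D$ and height $O(W+\ell)$. This is impossible, since $h(\xi)\sim W\ell/D$.

\medskip\noindent\emph{Step 4: the order of vanishing.}
Let $\tau$ be the order of the power series $\Phi^*(\xi)$ at $t=a$. We claim that
\begin{equation}\label{eq:tau}
\tau=o(W).
\end{equation}

Among the coefficients of $\Phi$, choose a maximal $k$-linearly independent family $G_1,\dots,G_p\in V$, so that $p\le D^{n+1}$. Some generalized Wronskian $\mathcal W=\det(\partial_t^{\gamma_i}G_l)$, with all $|\gamma_i|<p$, is non-zero. For a bounded exponent $c_1$, the element $\Delta^{c_1}\mathcal W$ lies in $\mathcal O_k[t,\phi]$. Its norm $F$ from $\mathcal F$ to $\Q(t)$ is a non-zero element of $\Z[t]$. The size of the determinant, the orders of the derivatives and the degree of $\mathcal F$ are all bounded. So $F$ has degree $O(W)$ and coefficients at most $e^{O(W)}$.

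Now $\Phi^*(\xi)$ is a non-trivial $L$-linear combination of the $G_l$. Substituting it for one column of the Wronskian shows that $\mathcal W$ has order at least $\tau-p$ at $a$. The quotient $F/(\Delta^{c_1}\mathcal W)\in\mathcal F$ is integral over $\Z[t]$, so it lies in $L[[t-a]]$. Hence $F$ has multiplicity at least $\tau-p$ at $a$. If \eqref{eq:tau} were false, Lemma \ref{product} would give a fixed non-zero polynomial vanishing at infinitely many $a$, contrary to (i).

Choose $\gamma$ with $|\gamma|=\tau$ such that $(t-a)^\gamma$ occurs in $\Phi^*(\xi)$. Let $\Psi(X)\in L[X]$ be the coefficient of $(t-a)^\gamma$ in $\Phi^*(X)$. Then $\deg\Psi<D$ and $\Psi(\xi)\neq0$.

\medskip\noindent\emph{Step 5: the lower bound.}
By the implicit function theorem with majorants, the Taylor coefficients of order at most $\tau$ of $1,\phi,\dots,\phi^{\mu-1}$ are polynomials in $a$, $b$ and $\Delta(a)^{-1}$ of degree $O(\tau+1)$. The coefficients of these polynomials lie in $\mathcal O_k$ and have conjugates at most $e^{O(\tau+1)}$. The monomials $t^\alpha$ contribute degree less than $W$ in each $a_i$. Therefore
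\[
h(\Psi(\xi))\le W\sum_ih(a_i)+Dh(\xi)+O\big(W+(\tau+1)\ell\big)\le(2\kappa+o(1))W\ell .
\]
At least a proportion $1/d$ of the embeddings $L\to\C$ are the identity on $\Q(a,\xi)$. By the product formula, one of these embeddings, say $\sigma$, satisfies
\begin{equation}\label{eq:lower}
\log|\Psi^\sigma(\xi)|\geq-(2d\kappa+o(1))W\ell .
\end{equation}

\medskip\noindent\emph{Step 6: the upper bound.}
The numbers $\sigma\theta_i$ are the roots of $\Pi(a,Y)$, so $\sigma\theta_i=\theta$ for some $i$. By Liouville's inequality, $|\Delta(a)|\geq e^{-O(\ell)}$. Hence there is a polydisc $U$ centred at $a$, with radius between $e^{-O(\ell)}$ and $e^{-\ell/\kappa}$, on which $|\Delta|\geq e^{-O(\ell)}$.

Apply $\sigma$ to the Taylor coefficients of $\phi$ and $f_i$. This gives a root $\phi^\sigma$ of $\Xi^\sigma$ and a root $f_i^\sigma$ of $\Pi$, both holomorphic and $O(1)$ on $U$. Since $f_i^\sigma(a)=\theta$ and $\Pi_2(a,\theta)\neq0$, we have $\Pi_1(t,f_i^\sigma)=0$ on $U$. Thus
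\[
|\Pi_2(t,f_i^\sigma)|=\frac{|\partial_Y\Pi(t,f_i^\sigma)|}{|\partial_Y\Pi_1(t,f_i^\sigma)|}\gg|\Delta(t)|\geq e^{-O(\ell)}\qquad(t\in U).
\]

The series $S_{i\nu}^\sigma$ are bounded by $e^{O(W+\ell)}$ on a fixed polydisc about the origin. On $U$ all coordinates are at most $2e^{-\ell/\kappa}$ in absolute value, so the Schwarz lemma gives
\[
\log|S^\sigma_{i\nu}(t)|\le-MW\ell/\kappa+O(W+\ell)\qquad(t\in U).
\]
Apply $\sigma$ to \eqref{eq:small}, recalling that $\Delta$ and $\Pi_2$ have rational coefficients. We find that the function $(\Phi^*)^\sigma(\theta)$ is at most $\exp(-(3d\kappa+o(1))W\ell)$ on $U$.

The coefficients of the polynomial $(\Phi^*)^\sigma(X)$ are at most $e^{O(W+\ell)}$ on $U$. By Cauchy's inequality and \eqref{eq:tau}, taking a Taylor coefficient of order $\tau$ costs a factor $e^{O(\tau\ell)}=e^{o(W\ell)}$. So the coefficients of $\Psi^\sigma$ are at most $e^{o(W\ell)}$, and
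\[
\log|\Psi^\sigma(\theta)|\le-(3d\kappa+o(1))W\ell .
\]
We may assume that $|\xi-\theta|\le1$, and then
\[
|\Psi^\sigma(\xi)|\le e^{o(W\ell)}\big(e^{-3d\kappa W\ell}+|\xi-\theta|\big).
\]
Comparing this with \eqref{eq:lower}, we obtain
\[
\log|\xi-\theta|\geq-(2d\kappa+o(1))W\ell\geq-3d\kappa Dh(\xi)=-c\,s\,h(\xi).\qedhere
\]
\end{proof}

\subsection{Division points near the node}

For $j\neq0,1728$ put $z=1/(j-1728)$. The curve
\[
\E_z:\ y^2+xy=x^3-36zx-z
\]
has invariant $j$. At $z=0$ it degenerates to a cubic with a node at $(0,0)$.

Put $z(q)=1/(j(q)-1728)=q+\cdots$. Both $\E_{z(q)}$ and the Tate curve have $c_4\equiv1$ and $c_6\equiv-1$ modulo $q$. So they are isomorphic by a change of variables whose coefficients are convergent series in $\Q[[q]]$, and which is the identity at $q=0$. Let $\pi$ be the resulting Tate uniformization of $\E_{z(q)}$.

Write the series of \cite[Chapter V]{ATAEC} in terms of $u$ and $v=q/u$. For $|q|<|u|<1$ they give
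\begin{equation}\label{eq:tate}
x(\pi(u))=u+v+\cdots,\qquad y(\pi(u))=-v+\cdots .
\end{equation}
These are fixed convergent series in $\Q[[u,v]]$, and the omitted terms have degree at least two. The formulas hold over $\C$ when $u$ and $v$ are small, and over any complete discretely valued field of residue characteristic zero. If $\zeta\ne1$ is a root of unity, the coordinates of $\pi(\zeta)$ lie in $\Q(\zeta)[[q]]$.

\begin{lemma}\label{node}
Let $S$ be a complete Noetherian local domain containing $\Q$, with maximal ideal $\mathfrak m$ and fraction field $F$. Let $0\neq z\in\mathfrak m$, and let $P_1,\dots,P_r\in\E_z(F)$, where $r\geq1$, have both coordinates in $\mathfrak m$. Let $m\geq2$ and $Q\in\E_z(\overline F)$. If $[m]Q$ lies in the group generated by the $P_i$, then $Q$ has at most $m$ conjugates over $F$.
\end{lemma}

\begin{proof}
Define $q\in\mathfrak m$ by $z=z(q)$. The pair of series \eqref{eq:tate} is invertible, so the coordinates of $P_i$ are its values at some $u_i,v_i\in\mathfrak m$. Then $P_i$ lies on both $\E_z$ and $\E_{z(u_iv_i)}$. Since $36x(P_i)+1$ is a unit, it follows that $z(u_iv_i)=z$, and so $u_iv_i=q$.

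Let $\zeta$ be a primitive $m$th root of unity, and let $S'\subset\overline F$ be obtained by adjoining $\zeta$ and all $u_i^{1/m},v_i^{1/m}$ to $S$. This is again a complete Noetherian local domain. The group $\operatorname{Gal}(\overline F/F)$ preserves it and acts continuously on it. Some discrete valuation ring dominates $S'$, and we apply Tate's theorem over the completion of its fraction field.

Put $q^{1/m}=u_1^{1/m}v_1^{1/m}$. If $w$ is one of $\zeta$, $q^{1/m}$ or $u_i^{1/m}$, then the series for the coordinates of $\pi(w)$ converge in $S'$. Hence, for $\sigma\in\operatorname{Gal}(\overline F/F)$,
\[
\sigma\pi(w)-\pi(w)=\pi(\sigma w/w)\in\langle\pi(\zeta)\rangle .
\]
The point $Q$ is an integral linear combination of these points $\pi(w)$. Its conjugates therefore lie in $Q+\langle\pi(\zeta)\rangle$, which has $m$ elements.
\end{proof}

\subsection{Completion of the proof}

Suppose that Theorem \ref{main1} is false. Then there is a sequence of data $(E,P_1,\dots,P_r,Q)$, satisfying its hypotheses with fixed $r,d,\kappa$, for which
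\begin{equation}\label{eq:contra}
\big(\lambda(Q)-\varepsilon\hh(Q)\big)/\ell\to\infty .
\end{equation}
Over an extension of degree at most $6$, the curve $E$ has an equation depending only on $j$, with coefficients of height $O(\ell)$. By \eqref{eq:local} and \eqref{eq:global},
\begin{equation}\label{eq:trivial}
\lambda(Q)\le6d\,\hh(Q)+O(\ell).
\end{equation}
Hence $\hh(Q)/\ell\to\infty$.

Suppose first that $\ell$ is bounded on a subsequence. By Northcott's theorem we may then assume that this equation and the points $P_i$ on it are constant. Siegel's theorem \cite[Theorem IX.3.1]{AEC} gives $\lambda(Q)/\hh(Q)\to0$, contradicting \eqref{eq:contra}. So $\ell\to\infty$. After a quadratic extension we take $E=\E_z$. Its complex Tate parameter satisfies $|q|\asymp|z|\asymp e^{-\ell}$.

\medskip\noindent\emph{Moving the generators to the node.}
Let $T=\pi(q^{1/2})$, a point of order two. For each $i$, one of $P_i$ and $P_i+T$ has the form $\pi(u)$ with $|q|^{3/4}\le|u|\le|q|^{1/4}$. Replace $P_i$ by this point, and add $T$ to the list of generators, increasing $r$ by one. The new group still contains $Q$, and it is defined over a field of degree at most $6d$. By \eqref{eq:tate} and \eqref{eq:global}, every coordinate of
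\[
\mathbf x=\big(z,x(P_1),y(P_1),\dots,x(P_r),y(P_r)\big)
\]
has absolute value $O(e^{-\ell/4})$ and height $O(\ell)$.

\medskip\noindent\emph{Choice of parameters.}
To each infinite subsequence attach the ideal of polynomials over $\Q$ that vanish at all its points $\mathbf x$. Pass to a subsequence whose ideal $\mathfrak p$ is maximal among these. A polynomial outside $\mathfrak p$ then vanishes at only finitely many terms, so $\mathfrak p$ is prime.

Let $\R$ be the quotient by $\mathfrak p$. Its elements can be evaluated at every $\mathbf x$. Since $\mathbf x\to0$, the origin defines a maximal ideal $\mathfrak o$ of $\R$. It contains $z\neq0$, so $g=\dim\R\geq1$. By Noether normalization there are algebraically independent $t_1,\dots,t_g\in\mathfrak o$ such that $\R$ is finite over $\Q[t]$. Let $\rho=[\Frac\R:\Q(t)]$. By the Chinese remainder theorem, choose $\chi\in\mathfrak o$ lying in none of the other maximal ideals of $\R$ that contain $t_1,\dots,t_g$.

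The sequence $a=t(\mathbf x)$ satisfies condition (i) of Proposition \ref{thue}, with some integer $\kappa'$ in place of $\kappa$. Let $c$ be the constant of that proposition for $g$, $6d$ and $\kappa'$. Only now do we fix an integer $m\geq2$, with
\begin{equation}\label{eq:m}
\varepsilon m>\max(2c\rho,\,6d).
\end{equation}
From here on, implied constants may depend on $m$.

\medskip\noindent\emph{Division by $m$.}
Write $Q=[m]Q'-R$, where $Q'$ lies in the group generated by the $P_i$ and $R=\sum[n_i]P_i$ with $0\le n_i<m$. We may assume that the $n_i$ are constant. Since $\hh(R)=O(\ell)$, we have
\[
\hh(Q)\sim m^2\hh(Q'),\qquad \hh(Q')/\ell\to\infty .
\]
Divide the smallest elliptic logarithm of $Q$ by $m$. By \eqref{eq:local}, this gives a point $Q''$ with
\[
[m]Q''=R,\qquad \log\|Q'-Q''\|\le-\lambda(Q)+O(\ell).
\]

If $Q''=O$ infinitely often, then for those terms $\lambda(Q')\geq(\varepsilon m^2+o(1))\hh(Q')$. The bound \eqref{eq:trivial} also holds for $Q'$, so this contradicts \eqref{eq:m}. We may therefore assume that $Q''\neq O$.

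The point $Q''$ has bounded degree and height $O(\ell)$. By \eqref{eq:local}, $\|Q''\|\geq e^{-O(\ell)}$, and $|x|\le e^{O(\ell)}$ within distance $\|Q''\|/2$ of $Q''$. Cauchy's inequality now gives
\begin{equation}\label{eq:close}
\log|x(Q')-x(Q'')|\le-\lambda(Q)+O(\ell)\le-(\varepsilon m^2+o(1))\hh(Q').
\end{equation}

\medskip\noindent\emph{The polynomial $\Pi$.}
The coordinate functions in $\R$ define points $\mathbf P_i$ of $\E_z$ over $\Frac\R$. Put $\mathbf R=\sum[n_i]\mathbf P_i$. Let $G_0\in(\Frac\R)[Y]$ be the monic polynomial whose roots are the $x$-coordinates of the non-zero points $\mathbf Q$ with $[m]\mathbf Q=\mathbf R$. In terms of the division polynomials, $G_0=\phi_m-x(\mathbf R)\psi_m^2$ if $\mathbf R\neq O$, and $G_0=\psi_m^2/m^2$ otherwise. For all but finitely many terms, $G_0$ specializes to the corresponding polynomial for $R$.

Choose $0\neq w\in\R$ with $wG_0\in\R[Y]$. The elements $w\,x(\mathbf Q)$ are integral over $\R$. The elements
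\[
t_1w\,x(\mathbf Q)+\chi
\]
are the roots of a monic polynomial $G\in\R[Y]$. Let $\Pi\in\Q[t,Y]$ be the monic squarefree part of the norm of $G$ from $\Frac\R$ to $\Q(t)$. After multiplying $w$ and $\chi$ by a positive integer, we have $\Pi\in\Z[t,Y]$.

We claim that $\Pi$ satisfies the hypothesis of Proposition \ref{thue} with $s=\rho m$. Work in an algebraic closure of $\Frac\Q[[t]]$. Since $\Q[[t]]$ is complete, its integral closure there is a local ring. Let $\mathfrak M$ be the maximal ideal. Let $f$ be a root of a monic irreducible factor $\Pi_1$ with $\Pi_1(0,0)=0$. The product of the conjugates of $f$ lies in $\mathfrak M$, and $\mathfrak M$ is Galois stable, so $f\in\mathfrak M$.

By the definition of the norm, there is an embedding $\iota$ of $\R$ over $\Q[t]$ such that
\[
f=t_1\,\iota(w)\,x(\mathbf Q)+\iota(\chi),\qquad [m]\mathbf Q=\iota(\mathbf R),
\]
for some point $\mathbf Q$. The first summand lies in $\mathfrak M$, so $\iota(\chi)\in\mathfrak M$. Now $\iota^{-1}(\mathfrak M)$ is a maximal ideal of $\R$ containing $t_1,\dots,t_g$ and $\chi$, so it equals $\mathfrak o$.

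The domain $S=\Q[[t]][\iota\R]$ is finite over $\Q[[t]]$, hence complete and local. Its fraction field has degree at most $\rho$ over $\Frac\Q[[t]]$. Its maximal ideal contains $\iota(z)$ and the coordinates of all the points $\iota(\mathbf P_i)$. By Lemma \ref{node}, $f$ has degree at most $m$ over $\Frac S$. Thus $\deg\Pi_1\le\rho m$, as claimed.

\medskip\noindent\emph{The contradiction.}
Put
\[
\theta=a_1w(\mathbf x)\,x(Q'')+\chi(\mathbf x),\qquad \xi=a_1w(\mathbf x)\,x(Q')+\chi(\mathbf x).
\]
Since $G$ divides a power of $\Pi$ in $\R[Y]$, we have $\Pi(a,\theta)=0$. The number $w(\mathbf x)x(Q'')$ is a root of a monic polynomial of fixed degree with bounded coefficients, so $\theta\to0$.

For all but finitely many terms, $a_1w(\mathbf x)\neq0$. Then $h(\xi)=2\hh(Q')+O(\ell)$, and so $h(\xi)/\ell\to\infty$. Also $[\Q(a,\xi):\Q]\le6d$. Proposition \ref{thue} and \eqref{eq:close} give
\[
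-c\rho m\,h(\xi)\le\log|\xi-\theta|\le-\big(\tfrac12\varepsilon m^2+o(1)\big)h(\xi).
\]
This contradicts \eqref{eq:m} and proves Theorem \ref{main1}. \qed

\section{Proof of Theorem \ref{main2}}\label{sec4}

In this section $E$ is a curve \eqref{eq:E} satisfying \eqref{eq:hyp}, and $P\in E(\Q)$ is non-torsion. Implied constants and the phrase ``$n$ large'' depend only on $\delta$. We have $h(j)\ll\log H\asymp\ell$. By \eqref{eq:local} and \eqref{eq:global},
\begin{equation}\label{eq:Dn}
\log D_n=n^2\hh(P)-\lambda([n]P)+O(\ell),\qquad \lambda([n]P)\geq-O(\ell).
\end{equation}

We first check Lang's lower bound for these curves, by the averaging argument of Hindry and Silverman \cite{HS}.

\begin{lemma}\label{lang}
We have $\hh(P)\gg\ell$.
\end{lemma}

\begin{proof}
Let $\mathbf B$ be the function of period one that equals $\alpha^2-\alpha+\frac16$ on $[0,1]$. Write $\hh=\sum_v\lambda_v$, summed over the places of $\Q$. Apply \cite[Theorems VI.3.4, VI.4.1 and VI.4.2]{ATAEC} over a finite extension of $\Q_v$. This gives homomorphisms $\alpha_v:E(\Q)\to\mathbb R/\Z$ such that
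\[
\lambda_v(Q)\geq\tfrac12\mathbf B(\alpha_v(Q))\log^+|j|_v-c_v\qquad(Q\neq O),
\]
where $c_v=0$ for finite $v$ and $c_\infty$ is absolute.

Let $M\geq2$. Among $P,[2]P,\dots,[10M]P$ choose $M$ points $Q_i$ whose images under $\alpha_\infty$ lie in an arc of length $1/10$. Then $\mathbf B(\alpha_\infty(Q_i-Q_k))>1/14$. Since $\mathbf B$ has non-negative Fourier coefficients, every place satisfies
\[
\sum_{i\neq k}\mathbf B(\alpha_v(Q_i-Q_k))\geq-M/6 .
\]
Averaging $\hh(Q_i-Q_k)$ over $i\ne k$, we find
\[
100M^2\hh(P)\geq\frac{\ell}{28}-\frac{h(j)}{12(M-1)}-O(1).
\]
Take $M$ large in terms of $\delta$. The lemma follows for large $\ell$, and only finitely many curves remain.
\end{proof}

The next lemma is Silverman's argument for primitive divisors \cite{Si88}.

\begin{lemma}\label{primitive}
If $n$ is large and $D_n$ has no primitive divisor, then $\lambda([n]P)\geq\frac12n^2\hh(P)$.
\end{lemma}

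\begin{proof}
Let $p$ be a prime dividing $D_n$. The indices $k$ with $p\mid D_k$ are the multiples of the least such index, so $p\mid D_{n/l}$ for some prime $l\mid n$. The formal group gives
\[
\ord_pD_n=\ord_pD_{n/l}+\ord_p l .
\]
This includes $p=2$, because the duplication series of a short Weierstrass equation is $2T+O(T^5)$. Hence $D_n$ divides $\prod_{l\mid n}lD_{n/l}$, the product being over primes. Since $\sum_l l^{-2}<0.46$, equation \eqref{eq:Dn} gives
\[
\lambda([n]P)\geq0.54\,n^2\hh(P)-O(\ell\log n).
\]
Now apply Lemma \ref{lang}.
\end{proof}

If $[n]P$ is integral, then $D_1=D_n=1$. So it suffices to prove part (b) of the theorem. Suppose that $D_1\le H^{1/\delta}$, that $n$ is large, and that $D_n$ has no primitive divisor. As in \cite{In}, we begin by bounding the height of $P$.

If $n\|P\|$ were less than half the length of the shortest non-zero period, we would have $\|[n]P\|\geq\|P\|$. Then \eqref{eq:local} and \eqref{eq:Dn} would give
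\[
\lambda([n]P)\le\lambda(P)+O(\ell)\le\hh(P)+O(\ell),
\]
contrary to Lemmas \ref{lang} and \ref{primitive}. Hence $\|P\|\geq e^{-O(\ell)}/n$, and
\[
\hh(P)=\log D_1+\lambda(P)+O(\ell)\le\log n+O(\ell).
\]

If $\log n\geq\ell$, then Lemmas \ref{david}, \ref{lang} and \ref{primitive} give $n^2\ll(\log n)^6$, so $n\ll1$.

If $\log n<\ell$, then $\hh(P)\ll\ell$. Apply Theorem \ref{main1} with $r=d=1$ and $\varepsilon=1/4$. We get
\[
\tfrac12n^2\hh(P)\le\lambda([n]P)\le\tfrac14n^2\hh(P)+O(\ell).
\]
By Lemma \ref{lang}, again $n\ll1$. This proves Theorem \ref{main2}. \qed

\section{Integral points in higher rank and in families}

\subsection{The Hall--Lang conjecture}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\Gamma$ be the group of rational points having a positive multiple in the group generated by the $P_i$. Modulo torsion, $\Gamma$ is a lattice of rank at most $r$, and it contains a full set of independent vectors of height $O(\ell)$. It therefore has a basis of height $O(\ell)$, with constants depending on $r$ and $\delta$. Adding two generators for the torsion subgroup, we see that $\Gamma$ is generated by at most $r+2$ points of height $O(\ell)$.

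Let $Q\in\Gamma$ be integral. Then $h(x(Q))=\log^+|x(Q)|$, so \eqref{eq:local}, \eqref{eq:global} and Theorem \ref{main1} give
\[
\hh(Q)=\lambda(Q)+O(\ell)\le\tfrac12\hh(Q)+O(\ell).
\]
Thus $\log^+|x(Q)|\ll\ell\ll\log H$.
\end{proof}

\subsection{Two classes of curves}

\begin{corollary}\label{families}
For each of the following families there is a constant $N$ such that $[n]P$ is not integral for any curve in the family, any non-torsion rational point $P$ on it, and any $n>N$.
\begin{itemize}
\item[(a)] The curves \eqref{eq:E} with $j\in\Z$ and $|4A^3+27B^2|\le|j|^k$, for a fixed $k\geq1$.
\item[(b)] The non-singular curves $y^2=x^3+A(t)x+B(t)$ with $t\in\Z$, where $A,B\in\Z[t]$ are fixed and $j(t)$ has a pole at infinity.
\end{itemize}
\end{corollary}

\begin{proof}
In case (a) we have $4\le H\le2|j|^{k+1}$, so \eqref{eq:hyp} holds with $\delta=1/(2k+2)$. In case (b) we have $|j(t)|\gg|t|$ and $H\le|t|^{O(1)}$ for large $|t|$. So \eqref{eq:hyp} holds with a fixed $\delta$ for all but finitely many $t$, and Siegel's theorem deals with the others.
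\end{proof}

With $k=6$, part (a) includes the curve $y^2=x^3-3j(j-1728)x+2j(j-1728)^2$ for every integer $j$ of large absolute value. Part (b) includes the Legendre curves $y^2=x(x+1)(x+t)$, because the usual change of variables to short Weierstrass form preserves integrality.

Two cases remain outside the method. If $|j|$ is smaller than every fixed power of $H$, the generators are not close enough to the node. If $\hh(P)/\log H$ is unbounded, the constant $\kappa$ in Proposition \ref{thue} is unbounded as well. The second case does not arise for integral multiples, but it is the reason for the condition on $D_1$ in Theorem \ref{main2}(b).

\end{document}
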